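\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Oh}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\ax}{\mathfrak a}
\newcommand{\bx}{\mathfrak b}
\newcommand{\der}{\rightsquigarrow}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cen}{cen}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The isomorphism problem for hyperbolic groups]{The isomorphism problem for hyperbolic groups is \PSPACE-complete}
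\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isomorphism of hyperbolic groups is decidable by work of Sela, Dahmani and Groves, and Dahmani and Guirardel, but their algorithms come without complexity bounds. Such bounds have been obtained for virtually free groups and for plain groups. We determine the complexity for the whole class, with no restriction on torsion or on the number of ends. If each group is given by a finite presentation and a linear isoperimetric constant in unary, then the isomorphism problem is \PSPACE-complete. In particular, it is in \PSPACE\ for groups given by Dehn's algorithm. The proof combines a version of the canonical representatives of Rips and Sela that has polynomial error, a folding process controlled by straight-line programs, and a method for certifying in polynomial space that a homomorphism is surjective.
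\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Dehn solved the word problem for surface groups by repeatedly replacing a subword with a shorter one. The groups in which this method works are now known to be exactly the hyperbolic groups, or equivalently the finitely presented groups that satisfy a linear isoperimetric inequality \cite{BH}. Stronger requirements on a length-reducing rewriting system lead to smaller classes, among them the virtually free groups and the plain groups.

The isomorphism problem is decidable in all of these classes. Krsti\'c \cite{Krstic} treated virtually free groups. Sela \cite{Sela} and Dahmani and Groves \cite{DGr} treated torsion-free hyperbolic groups, and Dahmani and Guirardel \cite{DGIso} completed the solution for all hyperbolic groups. Work on complexity has concentrated on the smaller classes. S\'enizergues and Wei\ss\ \cite{SW} placed the problem in \PSPACE\ for virtually free groups given by a free subgroup and its cosets. Dietrich, Elder, Piggott, Qiao and Wei\ss\ \cite{DEPQW} placed it in $\Sigma_3^{\mathsf P}$ for plain groups given by inverse-closed finite convergent length-reducing rewriting systems, and pointed to complexity bounds as the next task after \cite{DGIso}. In a related direction, Ciobanu and Elder \cite{CE} showed that equations over any one fixed hyperbolic group can be solved in polynomial space.

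In this article we settle the complexity of the isomorphism problem for all hyperbolic groups. A bare presentation is not a suitable input, since a computable bound for such inputs would let us recognise the trivial group. We therefore include a constant that witnesses hyperbolicity.

\begin{definition}
A \emph{hyperbolic presentation} is a finite presentation $\langle S\mid R\rangle$ together with an integer $\kappa$, written in unary, with the promise that every word $w$ representing the identity is freely equal to a product of at most $\kappa|w|$ conjugates of relators and their inverses.
\end{definition}

\begin{theorem}[Isomorphism of hyperbolic groups]\label{thm:main}
The isomorphism problem for groups given by hyperbolic presentations is \PSPACE-complete. It is \PSPACE-hard already for virtually free groups.
\end{theorem}

\begin{remark}
An inverse-closed finite length-reducing rewriting system that reduces every word representing the identity to the empty word is a hyperbolic presentation with $\kappa=1$. So the upper bound applies to all groups given by Dehn's algorithm. Both groups are part of the input, and their finite subgroups may have exponential order.
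\end{remark}

Let us describe the idea of the proof. Hyperbolic groups are Hopfian, so it suffices to find epimorphisms in both directions. We search for a \emph{derivation}, a sequence of simple manipulations of equations which shows that an epimorphism $G_0\to G$ exists. A derivation may be very long, but each of its lines has polynomial size. Soundness is immediate, and the work lies in showing that isomorphic groups always admit such a derivation.

Given an isomorphism, we draw the relators of $G_0$ as thin triangles in $G$ and gradually fold their sides together. After suitable Dehn twists, every stage has a short description by straight-line programs. The process ends with a small graph that carries the image of $G_0$. It remains to certify that this graph carries all of $G$. This is the main difficulty, because generation is undecidable in hyperbolic groups. Here we use the hyperbolicity of $G_0$. Folding in the opposite direction gives a chain of small presentations that starts at the presentation of $G$, and we transport a certificate of generation along this chain.

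Several ingredients have their origin in earlier work. Canonical representatives are due to Rips and Sela \cite{RS}, and were adapted to torsion in \cite{DGEq}. Our folding uses Stallings folds \cite{Stallings} and proceeds scale by scale, as does Plandowski's algorithm for word equations \cite{Pl}. The reason that the certificates stay small goes back to Delzant's finiteness theorem for images of one-ended groups \cite{Delzant}. For groups with more than one end we use Dunwoody's tracks \cite{Dunwoody} and, as in \cite{SW}, slide moves. We do not use JSJ decompositions.

\subparagraph*{Outline.}
Section~\ref{sec:der} introduces derivations. Section~\ref{sec:bands} analyses the folding process, and Section~\ref{sec:canon} constructs canonical paths with polynomial error. Section~\ref{sec:gen} transports certificates along chains, and Section~\ref{sec:chain} builds the chain. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}.

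\subparagraph*{Notation.}
The size of the input is $n$. A quantity is \emph{polynomial} if it is bounded by a polynomial in $n$ that does not depend on the input, and \emph{exponential} if its logarithm is polynomial. The letter $N$ always denotes a polynomial quantity. A group element is \emph{short} if it has polynomial length. Whenever we speak of a sequence of objects of polynomial size, one bound applies to all of its terms, and the sequence may have any length. We write $G_x$ for the stabiliser of $x$. A \emph{$G$-graph} is a connected graph on which $G$ acts with finite stabilisers.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Presentations and derivations}\label{sec:der}

\paragraph{Hyperbolic groups}
Let $G$ be given by a hyperbolic presentation $\langle S\mid R\rangle$, with Cayley graph $X$. A cocompact action of $G$ on a tree without inversions is \emph{terminal} if the edge stabilisers are finite and the vertex stabilisers are finite or one-ended. A \emph{collapse} contracts the orbit of an edge $e$ whose ends lie in different orbits, one of them having stabiliser $G_e$. Its inverse is an \emph{expansion}. A tree is \emph{reduced} if it admits no collapse. We use the following known facts.

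\begin{lemma}\label{lem:facts}\leavevmode
\begin{enumerate}
\item Geodesic triangles in $X$ are $\delta$-thin for a polynomial $\delta\geq1$. The word problem can be solved in space polynomial in $n$ and the length of the word.
\item For a finite non-empty $A\subseteq G$, the set $\cen(A)$ of points that minimise the greatest distance to $A$ has diameter $\Oh(\delta)$. Hence every finite subgroup preserves a set of diameter $\Oh(\delta)$. Its order is at most an exponential number $b$, and it has a generating set of size at most $\log_2 b$.
\item If $g$ moves $x$ and $y$ by at most $r$, then it moves each point of a geodesic from $x$ to $y$ by at most $r+\Oh(\delta)$.
\item Every epimorphism $G\to G$ is an isomorphism.
\item Terminal trees exist. Any two with at most $N$ orbits of edges are connected by collapses and expansions through trees with at most $N+1$ orbits of edges.
\end{enumerate}
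\end{lemma}

For (1)--(3) see \cite[III.H and III.$\Gamma$]{BH}. The bound on $\delta$ comes from the proof of \cite[Theorem III.H.2.9]{BH}; see also \cite{CCPP}. Item (4) is proved in \cite{WR}. Terminal trees exist by \cite{Dunwoody}. Reduced terminal trees are connected by slides \cite[Theorem 7.2]{GL}, \cite[Corollary 3.5]{CF}, and a slide is an expansion followed by a collapse.

A one-ended subgroup fixes a unique vertex of any tree with finite edge stabilisers. So all terminal trees have the same infinite vertex stabilisers. Moreover, a cocompact tree with finite edge stabilisers is terminal as soon as each of its vertex stabilisers fixes a point in some terminal tree.

\paragraph{Derivations}
We consider words in $S$, a supply of variables, and their inverses. A \emph{state} is a pair $(\Sigma,U)$ of finite sets of words, where $q\in\Sigma$ is read as the equation $q=1$. The state is \emph{true} if $\Sigma$ has a solution in $G$ for which the values of $U$ generate $G$. The state $(\emptyset,S)$ is true. If $G_0=\langle S_0\mid R_0\rangle$ and we regard $S_0$ as a set of variables, then $(R_0,S_0)$ is true exactly when $G_0$ maps onto $G$.

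Fix a bound $W$. A word $q$ is \emph{provable} from $\Sigma$ if a set containing $q$ can be reached from $\Sigma$, through sets of total length at most $W$, by the following steps. We may delete a word. We may also add a word that is equal, in the free product of $G$ with the free group on the variables, to a product of at most two conjugates of present words or their inverses, with conjugators of length at most $W$. We write $u\equiv v$ if $u^{-1}v$ is provable. Note that an induction of any length is allowed, as long as each step needs only the previous one.

A \emph{derivation of width $W$} is a sequence of states of total length at most $W$, each obtained from the previous one by one of these rules.
\begin{itemize}
\item[(R1)] Add equations, possibly in new variables.
\item[(R2)] Delete an equation that is provable from the others.
\item[(R3)] Delete an equation $x=w$, where the variable $x$ occurs nowhere else in the state.
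\item[(R4)] Delete a word from $U$; or add a word $u$ with $u\equiv v$, where $v$ is a product of at most two members of $U^{\pm1}$; or conjugate all of $U$ by one word.
\end{itemize}
We write $\sigma\der\sigma'$ if there is a derivation of polynomial width from $\sigma$ to $\sigma'$.

\begin{lemma}\label{lem:sound}
If there is a derivation from $\sigma$ to a true state, then $\sigma$ is true. The existence of a derivation of width $W$ between two given states can be decided in space polynomial in $n+W$.
\end{lemma}
\begin{proof}
For each rule, a generating solution of the new state gives one of the old state. Provability and derivability are reachability problems on objects of size polynomial in $n+W$, so Lemma~\ref{lem:facts}(1) and Savitch's theorem apply.
\end{proof}

The rules allow \emph{substitution}. We add a new system of equations, set each old variable equal to a word in the new ones, delete the old equations if they have become provable, rewrite $U$, and remove the old variables by (R3).

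\begin{lemma}\label{lem:peel}
Let $g,h\in G$. Suppose that a variable $x$ does not occur in $U$, and that it occurs in $\Sigma$ only in equations $(g^{-1}cg)x=x(h^{-1}ch)$ with short constants. Then these equations can be removed by a derivation of polynomial width.
\end{lemma}
\begin{proof}
Let $gs$ be the next vertex on a geodesic from $g$ to $h$. The substitution $x=sx'$ replaces $g$ by $gs$. Continue along the geodesic; the constants stay short by Lemma~\ref{lem:facts}(3). When $g=h$, substitute $x=1$.
\end{proof}

\paragraph{The state of a graph}
A non-empty subset of $G$ is \emph{small} if its diameter is at most $\rho$, a polynomial that we choose in Lemma~\ref{lem:canon}. A \emph{placed graph} is a $G$-graph $Y$ without inversions in which each vertex $v$ is equivariantly assigned a small set $[v]$, its \emph{place}. We may declare an orbit of edges to be \emph{labelled} if the places of its ends are at polynomial distance.

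Suppose that $Y$ has polynomially many orbits of edges. In each orbit choose an oriented edge $e$, and choose points $g_e,h_e$ in the places of its ends. Take a variable $x_e$ and the equations
\[(g_e^{-1}cg_e)\,x_e=x_e\,(h_e^{-1}ch_e),\]
where $c$ runs over at most $\log_2b$ generators of $G_e$. If $e$ is labelled, add $x_e=g_e^{-1}h_e$. If $g,h$ are points in the places of the ends of $ae$, where $a\in G$, then the \emph{word} of $ae$ from $g$ to $h$ is
\[(g^{-1}ag_e)\,x_e\,(h_e^{-1}a^{-1}h).\]
Its constants have length at most $\rho$. Up to $\equiv$ it does not depend on the choice of $a$, since we can move generators of $G_e$ past $x_e$ one at a time.

Choose a point in the place of each vertex of a path. The path is \emph{tame} if there are words $w_0=1,w_1,w_2,\dots$ of polynomial length such that $w_i\equiv w_{i-1}u_i$, where $u_i$ is the word of the $i$th edge. The last $w_i$ is \emph{the word of the path}. By induction it is unique up to $\equiv$. A concatenation of polynomially many tame paths is tame. There are two basic examples.
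\begin{itemize}
\item A path of labelled edges whose places stay in a ball of polynomial radius is tame. Its word from $g$ to $h$ is the constant $g^{-1}h$.
\item A \emph{straight-line program} in $Y$ is a list of paths, each of which is an edge or a concatenation of translates of two earlier paths or their reverses. A program of polynomial size can be added to a state, with one variable and one defining equation per path, and removed again by (R3). Its paths are then tame, since each prefix is a concatenation of polynomially many of them.
\end{itemize}

The graph may come with polynomially many orbits of \emph{loops}, given by programs of polynomial size. For each we add the program and the equation saying that the word of the loop is $1$. This completes $\Sigma$.

Fix a vertex $v_0$ and $g_0\in[v_0]$. A \emph{returning path} runs from $v_0$ to some $av_0$, and is read from $g_0$ to $ag_0$. A spanning tree of $Y/G$ gives the usual generators of the fundamental group of the quotient graph of groups: one for each edge orbit, and one for each chosen generator of a vertex stabiliser. These are returning paths of polynomial length. Let $U$ be the set of their words, and put $\sigma(Y)=(\Sigma,U)$.

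\begin{lemma}\label{lem:tame}
The word of any tame returning path can be added to $U$ by a derivation of polynomial width. This remains so if further equations are present and are used for tameness.
\end{lemma}
\begin{proof}
Complete each prefix to a returning path along the spanning tree. Its word has polynomial length. Consecutive words differ by an edge generator and by elements of vertex stabilisers. We multiply by the latter one generator at a time, and every partial product in a stabiliser is written with a single short constant. We keep only the latest word.
\end{proof}

It follows that the states given by different choices can be derived from one another.

\begin{lemma}\label{lem:ops}
Let $Y,Y'$ be placed graphs as above. Suppose that $Y'$ arises from $Y$ by one of the following equivariant operations, and that the words of the loops of $Y$ become provably trivial.
\begin{enumerate}
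\item Label an edge, subdivide an edge, undo a subdivision, or attach a free orbit of pendant edges.
\item Collapse an edge, or fold two edges with a common origin, where the identified vertices have equal places.
\item Identify the ends of a tame path $\gamma$, where these have equal places and the word of the resulting closed path is provably trivial in $\sigma(Y')$.
\end{enumerate}
Suppose also that labelled edges remain labelled. Then $\sigma(Y)\der\sigma(Y')$.
\end{lemma}
\begin{proof}
To undo a subdivision, express one half of the edge by the whole edge and the other half. Then remove the other half by Lemma~\ref{lem:peel}, or by substitution if it is labelled. In all other cases substitute for each edge the word of its image. The old equations become provable.

In (1) the new generators are words of old returning paths. In (2) let $\gamma$ be the collapsed edge or the path across the two folded edges. In (2) and (3), two vertices with the same image in $Y'$ are joined by a concatenation of translates of $\gamma^{\pm1}$. All its junctions have the same place, so with the new equations it is tame and its word is a short constant. Each generator of $\sigma(Y')$ lifts to a returning path of $Y$ once polynomially many such paths are inserted. Now apply Lemma~\ref{lem:tame}.
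\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bands and straight-line programs}\label{sec:bands}

\paragraph{Triangle complexes}
A \emph{triangle complex} is a simply connected $2$-complex whose $2$-cells have at most three sides, and on which $G$ acts with finite vertex stabilisers and freely on edges and $2$-cells. Missing sides are regarded as sides of length zero. Its \emph{size} is the number of orbits of cells. An example is the Cayley complex of a presentation whose relators have been cut into triangles.

Suppose that a $G$-graph $Y$ with polynomially many orbits becomes simply connected when polynomially many orbits of loops are filled, each given by a program of polynomial size. Then we obtain a triangle complex $Q(Y)$ of polynomial size with the same vertices. Replace each orbit of edges by a free orbit, and add bigons for generators of the edge stabilisers. Fill the loops of length at most three directly. For each other loop, add an edge and a triangle for every line of its program, and fill the last edge. Inversions in $Y$ are allowed here.

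A \emph{base} of a triangle complex is an invariant spanning subgraph from which the other orbits of edges arise in succession, each joining the ends of a path of length two.

\begin{definition}
We write $Q\preceq Q'$ if the vertices of $Q$ can be assigned non-empty sets of vertices of $Q'$, equivariantly, so that the sets of two vertices that are equal or adjacent in a fixed base of $Q$ have a union of polynomial diameter. A \emph{chain} is a sequence $Q_0\preceq Q_1\preceq\dots\preceq Q_m$ of triangle complexes of polynomial size.
\end{definition}

If $Y'$ arises from $Y$ by an operation from Lemma~\ref{lem:ops}, and both complexes are defined, then $Q(Y)\preceq Q(Y')$.

\paragraph{Bandings}
Subdivide the edges of a triangle complex $K$ into \emph{unit edges}. We allow an edge to have length zero, in which case it is to be collapsed. Suppose that we have an equivariant map from the subdivided graph to a $G$-graph without inversions, which sends each edge of $K$ to a reduced path. A \emph{band} at a corner of a triangle is a pair of initial segments of the two sides, possibly of length zero, that have the same image. Its \emph{inner end} is the end away from the corner. A \emph{banding} is an equivariant choice of one band at each corner, such that the two segments in any one side do not overlap. What remains of a side is its \emph{central side}.

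The bands generate an equivalence relation on the $1$-skeleton, whose classes we call \emph{leaves}. The quotient is the \emph{leaf graph} $L$. It is a $G$-graph without inversions. The central sides of a triangle form a \emph{central loop} in $L$. Filling these loops makes $L$ simply connected, because the result is a quotient of $K$ with connected fibres.

The graph $L$ can be huge, but it has few branch points. Part (2) of the next lemma is a version of the compression arguments in \cite{PR,KP18}.

\begin{lemma}\label{lem:natural}
Let $\Gamma$ be a $G$-graph with $\Oh(N)$ orbits of edges, subdivided and mapped as above. Let $Y$ be the quotient obtained by identifying $\Oh(N)$ orbits of pairs of segments with equal images. Call the vertices of $\Gamma$, the ends of these segments, and any $\Oh(N)$ further orbits of subdivision points \emph{special}, and \emph{mark} their images in $Y$.
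\begin{enumerate}
\item Unmarked vertices have valence two. There are $\Oh(N)$ orbits of \emph{natural edges}, that is, of arcs between consecutive marked vertices.
\item If a segment of an edge of $\Gamma$ maps to a path of $m\geq1$ natural edges, then this path has a straight-line program of size $\Oh(N\log^2(2m))$.
\end{enumerate}
\end{lemma}
\begin{proof}
A segment that contains no special point lies in every identified segment that it meets, so it can be carried across that identification. Hence small neighbourhoods of all the preimages of an unmarked vertex are identified to a single arc. Likewise, a segment that starts at a preimage of a marked vertex can be carried along until it contains a special point. So each direction at a marked vertex is the image of a direction at a special point. This proves (1).

For each special point and each direction at it, let $P_i$ be the longest path with at most $2^i$ natural edges that runs from it within its edge of $\Gamma$. By the previous paragraph, any path as in (2) with $m\leq2^i$ consists of a reversed prefix of one $P_i$ followed by a prefix of another. Thus $P_{i+1}$ consists of $P_i$ and two such prefixes. A prefix of a path with a program of depth $d$ needs at most $d$ further lines and has depth at most $d$. So the $P_i$ have depth $\Oh(i)$, and passing from $i$ to $i+1$ costs $\Oh(N(i+1))$ lines.
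\end{proof}

We always mark the midpoints of natural edges that are inverted by $G$. In $\sigma(Y)$ and $Q(Y)$ we use the marked vertices and the natural edges.

\paragraph{Periodicity}
For the rest of this section, $K$ is a banded triangle complex of size $N$ on which $G$ acts freely, and its central sides have length at most an exponential number $B$. We erase the unmarked vertices of $L$ and their preimages. Then
\begin{equation}\label{eq:tight}
\text{every edge of $L$ has an end whose leaf contains a vertex of $K$ or an end of a band.}
\end{equation}
Consider all free banded triangle complexes that have the same quotient $K/G$, the same leaf graph, and the same images of vertices and central sides. We replace $K$ by one of them for which the total length of the edges of $K/G$ is least.

For $\ell\in\N$, \emph{trim} each band to the points at distance at least $\ell$ from both of its ends. Let $Y_\ell$ be the quotient of the $1$-skeleton by the trimmed bands, so that $Y_0=L$. The next lemma plays the role of the bound on the exponent of periodicity for word equations \cite{KP96}. We need a different proof because the leaf graph must not change.

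\begin{lemma}\label{lem:period}
There is an exponential $\Theta$ with the following property. If two unit edges in one edge of $K$, equally directed and at distance $q>0$, have images in the same orbit of directed edges of $Y_\ell$, then $\ell\leq\Theta q$.
\end{lemma}
\begin{proof}
Put $k=bq$ and assume that $\ell>k$. Let $F$ be the group of lifts of elements of $G$ to the universal cover of $L$. Pull back the edges and bands of $K$ to this tree, obtaining an $F$-complex $\widehat K$. The two unit edges are related by a non-empty sequence of trimmed bands, and the untrimmed bands carry along $\ell$ further unit edges on each side. So some $g\in F$ shifts a segment of length $2\ell$ in an edge $I_0$ of $\widehat K$ by $q$. Let $\ax\cong\R$ be the axis of $g$.

Distinct translates of $\ax$ overlap in length less than $k$. Indeed, suppose that a conjugate $g'$ of $g^{\pm1}$ agrees with $g$ along an overlap of length $k$. Then the $b+1$ elements $g^{-i}g'^i$ with $0\leq i\leq b$ fix a vertex. Two of them coincide, so $g$ and $g'$ have a common power and the same axis.

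Let $E$ be the group of elements that act on $\ax$ by translations, and let $\tau\colon E\to\Z$ record the translation. Its kernel $C$ has order at most $b$. The number $m=|C|\,|\Aut C|$ is exponential, and all $m$th powers in $E$ are central.

A \emph{sheet} is an edge of $\widehat K$ that meets $\ax$ in an interval of length at least $k$. A \emph{link} is a band that does so; it joins two sheets. Let $\Pi$ be the component of $I_0$ in the graph of sheets and links. Let $\Lambda$ be its stabiliser in the stabiliser of $\ax$, and put $\Lambda^+=\Lambda\cap E$. Then $g\in\Lambda^+$. Call a link \emph{irregular} if its inner end lies on $\ax$. The other links join sheets with equal intervals. The last $k$ unit edges of a band lie on at most one translate of $\ax$, so there are $\Oh(N)$ orbits of irregular links. Hence contracting the regular links and dividing by $\Lambda^+$ turns $\Pi$ into a graph with $\Oh(N)$ edges. Choose a spanning tree in it. The translations $t_1,\dots,t_r$ given by the fundamental cycles generate $\tau(\Lambda^+)$.

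\smallskip
\emph{Step 1: each $|t_i|$ is at most an exponential multiple of $q$.}
Call $v\colon\N\to\R$ \emph{additive} if $v(j)=0$ for $j\leq2k+B$ and
\[v(|Z\cap\bx|)=v(|Z'\cap\bx|)+v(|Z''\cap\bx|)\]
for every side $Z$ with band segments $Z',Z''$ and every translate $\bx$ of $\ax$. This equation is automatic unless $Z\cap\bx$ is longer than $2k$ and contains an end of the central side. That happens for at most four $\bx$ per side. So there are $\Oh(N)$ equations, with bounded coefficients.

To a link between sheets whose intervals have lengths $j$ and $j'$ assign the number $\pm(v(j')-v(j))/2$, where the sign is the direction in which the band runs from its corner. Let $t_i(v)$ be the sum over the $i$th cycle. The two intervals share the end nearer to the corner. So for $v=\mathrm{id}$ the assigned number is the difference of their midpoints, and $t_i(\mathrm{id})=t_i$.

We claim that for additive $v$ the vector $(t_i(v))$ is a multiple of $(t_i)$. The free group $\pi_1(L)\leq F$ does not reverse $\ax$, so the lines in $\pi_1(L)\ax$ are oriented. For an oriented edge of $K$ with lift $Z$, sum $\pm v(|Z\cap\bx|)$ over these lines $\bx$, with signs given by the orientations. By additivity this is a cocycle on $K$. As $K$ is simply connected, it is the coboundary of a function $u$ on the vertices. The cocycle is $E$-invariant, so $u(hx)-u(x)=\chi(h)$ for a homomorphism $\chi\colon E\to\R$. This homomorphism is a multiple of $\tau$. To each sheet assign the value of $u$ at its origin, plus the terms of the lines that it meets before $\ax$, plus half the term of $\ax$. Across a link this value changes by the number assigned to the link, and under $h\in E$ it changes by $\chi(h)$. The claim follows.

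The identity function satisfies the conditions for additivity up to errors $\Oh(k+B)$. By Cramer's rule, on the $\Oh(N)$ relevant lengths it differs from some additive function by at most an exponential multiple of $k+B$. If $(t_i(v))=0$ for all additive $v$, this bounds the $t_i$. Otherwise Cramer's rule gives an integer-valued additive $v$ with exponential values and $(t_i(v))\neq0$. Then $(t_i)$ is proportional to an integer vector with exponential entries, and $\gcd(t_1,\dots,t_r)$ divides $q$. The bound follows again.

\smallskip
\emph{Step 2: a product region.}
Let $\Delta\geq k+B$ be an exponential multiple of $q$ that bounds all $|t_i|$. Assign to each sheet $I$ of $\Pi$ a point $s(I)\in\ax$, constant on a lift of the spanning tree and $\Lambda^+$-equivariantly. If $\Lambda$ contains a reflection, average to make $s$ $\Lambda$-equivariant. Then $s$ is constant across regular links and changes by at most $\Delta$ across irregular ones. The \emph{height} of the point of $I$ at position $x\in\ax$ is $x-s(I)$. Elements of $\Lambda^+$ preserve heights and reflections negate them.

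Call a height \emph{critical} if it is $0$, or the height of an end of the interval of a sheet, or the height of the inner end of an irregular link. There are $\Oh(N)$ critical heights. Suppose, for a contradiction, that $\ell$ exceeds $N^2m\Delta$ by a large constant factor. Then $I_0$ contains all heights in some interval $[\eta-w,\eta+w]$ without critical heights, where $w$ exceeds $Nm\Delta$ by a large constant factor.

Let $\Xi$ be the component of $I_0$ in the subgraph of $\Pi$ formed by the sheets and links that contain the height $\eta$. Each of these contains all heights within $w/2$ of $\eta$. These parts of the sheets contain no end of a band, since that band would be an irregular link, and they meet no central side. The points of height $\eta$, joined by arcs across the links, form a two-sided track in $\widehat K$. Its translates are equal or disjoint, because $|\eta|>w$ and distinct lines overlap in length less than $k$. Its stabiliser $F_\Xi$ lies in $E$ and has $\Oh(N)$ orbits of irregular links in $\Xi$.

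If $\tau(F_\Xi)=0$, then $s$ varies by $\Oh(N\Delta)$ on $\Xi$. The leaves of the points of height near $\eta$ then stay within $w/2$ of this height, contrary to~\eqref{eq:tight}. So some fundamental cycle of $\Xi/F_\Xi$ gives an element $h$ with $0<\tau(h)\leq\Oh(N\Delta)$. Put $z=h^m$ and $t=\tau(z)$. As $z$ is central, every sheet $I$ of $\Xi$ is joined to $zI$ by a path in $\Xi$ with $\Oh(Nm)$ irregular links. Heights change by $\Oh(Nm\Delta)$ along this path. Therefore:
\begin{itemize}
\item[($*$)] a point of $I$ whose height is within $2t+2\Delta$ of $\eta$ lies in the same leaf as the points of $zI$ and $z^{-1}I$ at the same position.
\end{itemize}

\smallskip
\emph{Step 3: a Dehn twist.}
In each sheet $I$ of $\Xi$ delete the heights between $\eta$ and $\eta+t$. Join the lower part of $I$ to the upper part of $z^{-1}I$; the two ends have the same position on $\ax$. Do the same in the links, and extend $F$-equivariantly. This is well defined because $z$ centralises $F_\Xi$. Divide by $\pi_1(L)$ and put back the centres of the triangles. We obtain a free banded $G$-complex $K'$ with $K'/G\cong K/G$, whose edges map to reduced paths in $L$ and have smaller total length.

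The product region has only become shorter by $t$, so ($*$) also holds in $K'$. Make the identifications ($*$) in both complexes. Each deleted segment is then identified with one that remains, the two $1$-skeleta become the same graph, and the bands identify the same pairs of points in it. So $K'$ has leaf graph $L$, and in particular $K'$ is connected. It is the cover of $K/G$ given by an epimorphism $G\cong\pi_1(K/G)\to G$, so it is simply connected by Lemma~\ref{lem:facts}(4). This contradicts the minimality of $K$.
\end{proof}

\begin{proposition}[Folding]\label{prop:zip}
Let $K$ be the triangulated Cayley complex of a presentation $\langle S_1\mid R_1\rangle$ of $G$ of polynomial size. Suppose that $K$ has a banding with leaf graph $L$ whose central sides have exponential length.
\begin{enumerate}
\item After changing the action on $K$ by an automorphism of $G$, there is a chain from $K$ to $Q(L)$.
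\item Suppose that $L$ is placed, and that the places along each central side stay in a ball of polynomial radius. Label the images of the central sides, and give $L$ no loops. Then $(R_1,S_1)\der\sigma(L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $K$ minimal as above. This does not affect $K/G$ or $L$. Collapse the edges of length zero, which gives $Y_\ell$ for large $\ell$. Pass from $Y_\ell$ to $Y_{\ell-1}$ one orbit of identifications at a time. When a band first appears we identify a pair of points across a triangle, and after that we extend it by folding unit edges. Lemma~\ref{lem:natural} applies to every graph in this sequence.

The parts of the bands used so far cut each triangle into at most four discs. We take the boundaries of these discs as loops; filling them gives a simply connected complex. Each loop consists of at most three segments of edges of $K$, each of length at most $4\ell+B$. The graph maps onto $Y_{\ell-1}$. So by Lemma~\ref{lem:period}, two passages of such a segment through the same orbit of directed natural edges are at least $\max\{1,(\ell-1)/\Theta\}$ apart. The segment therefore has exponentially many natural edges, and Lemma~\ref{lem:natural} gives it a program of polynomial size. Consecutive graphs differ by operations from Lemma~\ref{lem:ops}. This proves (1).

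For (2), pull back the places from $L$. Since $G$ acts freely on $K$, we can choose the points in the places equivariantly. The first state is then the triangulated presentation, which is derived from $(R_1,S_1)$ by naming the diagonals. When two points are identified, one loop is cut into two new loops, and either of them serves as $\gamma$ in Lemma~\ref{lem:ops}(3). A fold changes a loop by a backtrack. All these paths are tame, so the old loops are provably trivial and Lemma~\ref{lem:ops} applies throughout. We reach $L$ with its central loops. Once the central sides are labelled, these loops are provably trivial and can be deleted.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Canonical paths}\label{sec:canon}

Rips and Sela \cite{RS} replace finitely many geodesic triangles by triangles whose sides agree exactly outside a central region. The radius of their region depends on the number of points in a ball, which is exponential for us. We obtain a polynomial radius from an averaging process in the manner of Mineyev \cite{Mineyev}, using nested sets as in proofs of boundary amenability \cite{Kai}. The final division into slices is that of \cite{RS}.

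Let $\KK$ be the barycentric subdivision of the complete graph on the small sets. A small set is its own place, and the midpoint between $A$ and $A'$ has place $\cen(A\cup A')$.

\begin{lemma}\label{lem:canon}
There is a polynomial $\rho$ such that for every polynomial $N$ there is a polynomial $p\geq\rho$ with the following property. Given $N$ triples of small sets, there is an equivariant family of embedded paths $[A,A']$ in $\KK$ between all pairs of small sets, with $[A',A]$ the reverse of $[A,A']$, such that:
\begin{enumerate}
\item the union of the places on any subpath is within Hausdorff distance $p$ of any geodesic between the places of its ends;
\item the triangle of paths on each given triple has bands such that the central sides have exponential length, and their places lie within $p$ of a centre of a geodesic triangle on the triple.
\end{enumerate}
\end{lemma}
\begin{proof}
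Let $V$ be the number of points in a ball of radius $\delta$. Put $M=\lceil2\log_2V\rceil+1$, and let $r$ be a sufficiently large constant multiple of $M\delta$.

\emph{Measures.} Fix $z\in G$, and call the sphere of radius $jr$ about $z$ \emph{level $j$}. For $w$ at level $j\geq2$ and $0\leq i\leq M+1$, let $A_i(w)$ be the set of points at level $j-1$ on geodesics from $z$ to points within $3\delta i$ of $w$. By thinness $|A_i(w)|\leq V$. A \emph{random step} from $w$ picks $i\in\{1,\dots,M\}$ uniformly, and then a uniform point of $A_i(w)$. Let $w'$ be at the same level with $d(w,w')\leq3\delta$. Then $A_i(w)$ and $A_i(w')$ both lie between $A_{i-1}(w)$ and $A_{i+1}(w)$. By the inequality of arithmetic and geometric means, the steps from $w$ and $w'$ can be coupled to agree with probability at least
\[\frac1M\sum_{i=1}^M\frac{|A_{i-1}(w)|}{|A_{i+1}(w)|}\geq V^{-2/M}\geq\frac12.\]
For $y\in G$, start at a uniform point of the highest level on the geodesics from $z$ to $y$, and take random steps down to level $1$. Let $\mu_{z,y}$ be the resulting distribution; if $d(z,y)<r$, let it be the point mass at $y$. By thinness and induction, at each level the walk is within $\delta$ of the point of that level on any geodesic from $z$ to $y$. So the walks for $y$ and $y'$ are within $3\delta$ of each other at all levels up to $(y\cdot y')_z/r$, where $(y\cdot y')_z$ is the Gromov product. In total variation we get
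\begin{equation}\label{eq:decay}
\|\mu_{z,y}-\mu_{z,y'}\|\leq2^{\,2-(y\cdot y')_z/r}.
\end{equation}

\emph{Cylinders.} Let $\phi_{A,A'}(z)$ be the expected distance between independent samples of $\mu_{z,y}$ and $\mu_{z,y'}$, for uniform $y\in\cen(A)$ and $y'\in\cen(A')$. For $\theta\in[r-1,r]$ put
\[\Cyl(A,A')=\{z\mid\phi_{A,A'}(z)>\theta\}.\]
Take a geodesic from $\cen(A)$ to $\cen(A')$. At its points that are at least $2r$ from the ends we have $\phi\geq2r-\Oh(\delta)$. Outside its $2r$-neighbourhood we have $\phi\leq3\delta$. So the cylinder contains the former points and lies in that neighbourhood.

Let $A,A',A''$ be one of the given triples, in any order, and take points $a,a',a''$ in $\cen(A),\cen(A'),\cen(A'')$. If $d(a,z)=(a'\cdot a'')_a-s$ with $s\geq0$, then \eqref{eq:decay} gives
\[|\phi_{A,A'}(z)-\phi_{A,A''}(z)|=\Oh(r2^{-s/r}).\]
For each $s$, only exponentially many such $z$ can lie in either cylinder. So there is a polynomial $s_0$ such that the sum of these differences, over all triples, all $s\geq s_0$ and all these $z$, is less than $1$. Choose $\theta$ outside all the corresponding intervals. Then $\Cyl(A,A')$ and $\Cyl(A,A'')$ agree in the ball of radius $(a'\cdot a'')_a-s_0$ about $a$.

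\emph{Slices.} For $u,z\in\Cyl(A,A')$ with $d(u,z)>100r$, say that $u$ is \emph{before} $z$ if it is nearer to $\cen(A)$, and \emph{after} $z$ otherwise. Exchanging $A$ and $A'$ exchanges these two notions. Let $f(z)$ be the number of points before $z$ minus the number after $z$. The \emph{slices} are the level sets of $f$, in increasing order. The value of $f$ strictly increases when we advance by more than $300r$. So the slices have diameter $\Oh(r)$ and follow the geodesic in order, up to an error $\Oh(r)$. We choose $\rho=\Oh(r)$ so that all slices and all sets $\cen(\cdot)$ are small.

Discard the slices up to the last one that meets $A$, and those from the first one that meets $A'$ onwards. Let $[A,A']$ pass through $A$, the remaining slices, and $A'$; let $[A,A]$ be constant. These paths are embedded and satisfy (1). Shrink the ball above by a sufficiently large multiple of $r$. In the smaller ball, the functions $f$ for $(A,A')$ and $(A,A'')$ differ by a constant. So the two paths agree until they come within $s_0+\Oh(r)$ of the centre of the triangle, and this gives the bands. The central sides have exponential length because slices are disjoint.
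\end{proof}

If two sets of a triple coincide, we pair the other two sides along their whole length.

A \emph{host} consists of a tree $T$ on which $G$ acts without inversions and with finite edge stabilisers, together with an equivariant choice of a small set, called a \emph{foot}, for each end of each edge. Take one copy of $\KK$ for each vertex of $T$, and for each edge of $T$ join its two feet in the corresponding copies by a \emph{bridge}. This is a placed graph. Feet can always be chosen, by Lemma~\ref{lem:facts}(2).

Let $Q$ be a triangle complex of polynomial size, and map its vertices equivariantly to small sets in the copies of $\KK$. Send each edge across the bridges of the geodesic in $T$, and along the paths of Lemma~\ref{lem:canon} in between. The sides of a triangle agree in pairs outside the copy at its median in $T$. We apply the lemma to the triples at which the triangles enter their median copies, one for each orbit. The result is a \emph{canonical banding} of $Q$.

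Its leaf graph $L$ inherits places from the host, and each edge of $Q$ embeds in $L$. We label the images of the central sides and give $L$ no loops. The central loops make $L$ simply connected, so contracting the components of the labelled subgraph gives a tree $T_L$. Its edges are the unlabelled natural edges. Each component maps into one copy of $\KK$, so $T_L$ is terminal if $T$ is.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Certifying generation}\label{sec:gen}

We now come to the key technical result. The chain in its statement may be of any length, so the proof has to restore all bounds after every step.

\begin{proposition}[Transport along a chain]\label{prop:transport}
Let $Q_0\preceq\dots\preceq Q_m$ be a chain, where $Q_0$ is the triangulated Cayley complex of $\langle S\mid R\rangle$. Then $Q_m$ has a canonical banding whose leaf graph $L$ satisfies $\sigma(L)\der(\emptyset,S)$.
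\end{proposition}
\begin{proof}
All complexes below have size bounded by one polynomial, and we fix $p$ accordingly. For $Q_0$, let the tree of the host be a point and map each vertex $g$ to $\{g\}$. Then all natural edges can be labelled, Lemma~\ref{lem:tame} adds $S$ to $U$, and everything else can be deleted.

It now suffices to prove the following. If $Q\preceq Q'$ and $L_1$ is the leaf graph of a canonical banding of $Q$, then $Q'$ has a canonical banding whose leaf graph $L'$ satisfies $\sigma(L')\der\sigma(L_1)$.

\smallskip
\emph{Step 1: a complex containing both.}
We enlarge $Q'$ by two equivariant operations. The first attaches a free orbit of pendant edges. The second \emph{closes} a path of length at most three: it identifies the ends of the path, if they differ, and attaches a triangle. Together they let us add an edge between any two vertices at polynomial distance, using polynomially many cells.

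For each orbit of vertices of $Q$, take a representative $w$ and a vertex $v$ in the set assigned to it, and attach a pendant edge from $v$ to a new vertex $\tilde w$. For each generator $c$ of $G_w$, add an edge from $v$ to $cv$ and close the path $\tilde w,v,cv,c\tilde w$. The new vertex now has stabiliser $G_w$, and we identify it with $w$. Next add the edges of the base of $Q$, then the other edges of $Q$ in order, and then its triangles. This gives a triangle complex $Q^+$ of polynomial size that contains $Q$ and $Q'$.

Take the host with tree $T_{L_1}$ whose feet are the places of the ends of the unlabelled natural edges of $L_1$. Map each vertex of $Q$ to its place in $L_1$, in the copy of $\KK$ given by its component. Map the vertices of $Q'$ in any equivariant way. Choose a canonical banding of $Q^+$. Let $L_2$ be its leaf graph, and let $L'$ be the leaf graph of its restriction to $Q'$. The constants of this banding depend only on $n$ and the size of $Q^+$, and not on the host.

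\smallskip
\emph{Step 2: $\sigma(L')\der\sigma(L_2)$.}
Follow the construction of $Q^+$. Pendant edges are covered by Lemma~\ref{lem:ops}(1). When a path is closed, at least two corners of the new triangle are already present. Fold the bands at these two corners, one unit edge at a time. The three central sides now form a path. Label it, and identify its ends by Lemma~\ref{lem:ops}(3). Then fold the third band, starting at its inner end. By Lemma~\ref{lem:natural}(1), every graph on the way has polynomially many orbits of natural edges.

\smallskip
\emph{Step 3: comparing the two bandings of $Q$.}
Call the given banding \emph{old} and the one from Step 1 \emph{new}. An edge $e$ of $Q$ embeds in $L_1$, so it follows a geodesic in $T_{L_1}$. At each vertex $v$ of that geodesic, $e$ has an old piece $\alpha(e,v)$ in the labelled component $v$, and a new piece $\beta(e,v)$ in the corresponding copy of $\KK$. The two pieces have the same places at their ends. By Lemma~\ref{lem:canon}(1) they follow the same geodesic of $X$. We measure distances between points by the distances between their places.

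Consider a triangle of $Q$, and let $v$ be the component that contains its old central loop. All three sides pass through $v$, so $v$ is its median. Away from $v$, both bandings pair entire pieces and bridges in the same way. At $v$, the old central sides are within $\Oh(p)$ of all three geodesics. So the old and the new central sides are all within $\Oh(p)$ of one point, the centre of the triangle. Using Lemma~\ref{lem:canon}(1) again, we obtain an absolute constant $\lambda$ with the following property.
\begin{itemize}
\item[($\dagger$)] Suppose that an old band carries $x\in\alpha(e,v)$ into $\alpha(e',v)$, and that $y\in\beta(e,v)$ is within $2p$ of $x$. Then the new band at the same corner carries $y$ into $\beta(e',v)$, unless $v$ is the median and $x$ is within $\lambda p$ of the centre.
\end{itemize}
Bands preserve places, so ($\dagger$) can be applied repeatedly without any growth in the distance from $x$ to $y$. We draw three conclusions about the image $L_Q$ of the edges of $Q$ in $L_2$.

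(a) \emph{The graph $L_Q$ has exactly one edge over each bridge.} A bridge is an edge of $L_1$, so its occurrences in $Q$ are connected by old bands, and hence by new ones. We mark the ends of these edges.

(b) \emph{Every other natural edge of $L_Q$ has diameter $\Oh(p)$.} Let $y$ be a point on it, lying in a piece $\beta(e,v)$. The piece $\alpha(e,v)$ is not a single point, and we take $x$ on it within $2p$ of $y$. Since $x$ lies on a labelled edge, its old leaf meets an old central side. Follow this leaf, carrying $y$ along by ($\dagger$). At some stage $y$ comes within $\Oh(p)$ of the centre of a triangle, in its median copy. Then a subpath of diameter $\Oh(p)$ joins $y$ to the end of a new band, which is marked. So every point of the natural edge is within $\Oh(p)$ of one of its two ends.

A \emph{shadow} of a point $x$ in a labelled component $v$ of $L_1$ is the image in $L_2$ of a point of $\beta(e,v)$ within $2p$ of $x$, for some $e$ such that $\alpha(e,v)$ contains $x$.

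(c) \emph{Any two shadows of $x$ are joined in $L_Q$ by a path that avoids the bridges and stays within $\Oh(p)$ of $x$.} For two shadows on one piece this is Lemma~\ref{lem:canon}(1). Any two occurrences of $x$ are connected by old bands. For each such band, either ($\dagger$) carries the shadow across, or we pass from one side to the other through the inner end of the new band, which is within $\Oh(p)$ of $x$.

\smallskip
\emph{Step 4: $\sigma(L_2)\der\sigma(L_1)$.}
By (b), we can label all natural edges of $L_Q$ other than the bridges. By (a), we can give the bridges the variables that they have in $\sigma(L_1)$. A generator in $\sigma(L_1)$ is the word of a returning path with polynomially many natural edges. Replace each labelled edge in it by a subpath of a new piece between shadows of its ends. Replace each unlabelled edge by its bridge, whose ends are shadows of its ends. Join consecutive shadows by (c), and use a fixed shadow of the base vertex as the base vertex of $L_2$.

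Between bridges the resulting path is labelled and stays in a ball of polynomial radius. So it is tame, and its word is the given generator, up to conjugation by one fixed short constant. By Lemma~\ref{lem:tame} and (R4), we can replace $U$ by the generators of $\sigma(L_1)$, after adding the equations of $\sigma(L_1)$. The remaining variables of $\sigma(L_2)$ are removed by substitution if they are labelled, and by Lemma~\ref{lem:peel} if they are not.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chains between isomorphic groups}\label{sec:chain}

Suppose that a second hyperbolic presentation $\langle S_0\mid R_0\rangle$ also defines $G$. Let $X_0$ be its Cayley graph and $K_0$ its triangulated Cayley complex. In this section, distances in $G$, small sets and canonical bandings refer to $X_0$. We construct a graph $D$ from $K_0$, following the method of Delzant and Potyagailo \cite{DP}, and then a chain that ends at $Q(D)$.

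Map $K_0$ equivariantly to a terminal tree, and let the \emph{tracks} be the components of the preimages of the midpoints of edges, as in \cite{Dunwoody}. Each track is finite and crosses each edge at most once. After discarding parallel copies, polynomially many orbits of tracks remain. The tracks cut $K_0$ into \emph{regions}, and the dual tree $T_D$ is terminal.

Divide an edge that meets $j$ tracks into $j$ \emph{crossing} segments alternating with $j+1$ \emph{gap} segments. At each corner, identify the two sides up to and including the last crossing segment of a track that cuts off this corner. What remains of a triangle is a central triangle of three gap segments. Finally, collapse all gap segments in regions with finite stabiliser. Let $D$ be the resulting $G$-graph. It has polynomially many orbits, and the central triangles make it simply connected. It has one separating edge for each track. The rest of $D$ consists of a point for each region with finite stabiliser, and a graph $D_H$ for each infinite vertex stabiliser $H$. Each $D_H$ is made simply connected by its own central triangles.

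For $x\in G$, let $r_H(x)$ be the vertex of $D_H$ nearest to the image of $x$ in $D$. The map $r_H$ is $H$-equivariant. It is $1$-Lipschitz, because an edge of $K_0$ has at most one gap segment in any region.

Let $T$ be any terminal tree with polynomially many orbits of edges. An \emph{attachment} $y$ assigns to each oriented edge $e$ whose origin has infinite stabiliser $H$ a $G_e$-orbit $y_e$ of vertices of $D_H$, equivariantly and with polynomial diameter. Form a graph $M(T,y)$ by replacing the vertex of $H$ by $D_H$. The edge $e$ now starts at a new vertex with stabiliser $G_e$, which is joined to all points of $y_e$. This graph is made simply connected by the central triangles and one loop of polynomial length for each generator of each $G_e$. So $Q(M(T,y))$ has polynomial size. We call two graphs \emph{equivalent} if there are chains in both directions between their triangle complexes.

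The attachment is \emph{good} if each $y_e$ is at polynomial distance from $r_H(x)$ for some $x\in G$ such that $G_ex$ has polynomial diameter. Good attachments exist by Lemma~\ref{lem:facts}(2).

\begin{lemma}\label{lem:good}
All graphs $M(T,y)$ with good attachments are equivalent to each other and to $D$.
\end{lemma}
\begin{proof}
Moving $y_e$ by a polynomial distance gives an equivalent graph. Suppose that $G_ex$ and $G_ex'$ have polynomial diameter. By Lemma~\ref{lem:facts}(3), so do the orbits of all points on a geodesic from $x$ to $x'$. Applying $r_H$ to these orbits, we see that all good attachments for one tree give equivalent graphs.

Now collapse an edge $e$ with an end $w$ such that $G_w=G_e$. If the other end has infinite stabiliser, then for each other edge $f$ at $w$ let $y_f$ be a $G_f$-orbit in $y_e$. The collapsed subtrees have diameter at most two, so the graphs before and after are equivalent. A good attachment stays good. The first assertion now follows from Lemma~\ref{lem:facts}(5). The bounds do not grow, since before each move we can return to attachments given by orbits of diameter $\Oh(\delta)$.

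The graph $D$ is equivalent to $M(T_D,y)$, where $y_e$ is the end of $e$ in $D_H$. Collapse $T_D$ to a reduced tree $T$ as above. Then $y_e$ is the vertex of $D_H$ nearest to $e$ in $D$. It remains to show that this attachment is good. Let $w$ be the other end of $e$ in $T$. We claim that there are $x\in G$ and $h\in G_w\setminus G_e$ such that the diameter of $G_ex$ and the distance $d(x,hx)$ are polynomial.

If $G_w$ is finite, then $G_w\neq G_e$ because $T$ is reduced, and we apply Lemma~\ref{lem:facts}(2) to $G_w$. If $G_w$ is infinite, take a canonical banding of $Q(D)$ in a host with a terminal tree, and let $L$ be its leaf graph. As $T_L$ is terminal, $G_w$ is the stabiliser of a labelled component. The group $G_e$ preserves this component, and it fixes a vertex of $L$ because it fixes one of $D$. So it fixes the nearest vertex $u$ of the component. The component has polynomially many $G_w$-orbits of natural edges, and all of them are labelled. Hence $G_w$ is generated by elements that move a point $x\in[u]$ by a polynomial distance. One of these lies outside $G_e$, which proves the claim.

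The element $h$ fixes $w$ and moves $e$. So the image in $T$ of at least one of $x$ and $hx$ lies on the same side of $e$ as $w$. The map $r_H$ sends that point to $y_e$. Thus $r_H(x)$ is within $d(x,hx)$ of $y_e$, and $y$ is good.
\end{proof}

\begin{proposition}\label{prop:chain}
For a suitable identification of $\langle S\mid R\rangle$ with $G$, there is a chain from the triangulated Cayley complex of $\langle S\mid R\rangle$ to $Q(D)$.
\end{proposition}
\begin{proof}
Give this complex a canonical banding in a host with a terminal tree, and let $L$ be the leaf graph. Proposition~\ref{prop:zip}(1) provides the identification and a chain to $Q(L)$. The tree $T_L$ is terminal. For an edge $e$ of $T_L$ that starts at a vertex $u$ of $L$ in the component with infinite stabiliser $H$, let $y_e$ be a $G_e$-orbit in $r_H([u])$. This attachment is good.

Send each vertex $u$ of that component to $r_H([u])$, and send each component with finite stabiliser to its vertex of $T_L$. The ends of a labelled edge have places at polynomial distance, and $r_H$ is $1$-Lipschitz. So $Q(L)\preceq Q(M(T_L,y))$. Lemma~\ref{lem:good} completes the chain.
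\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}\label{sec:main}

The algorithm tests the condition in the following proposition.

\begin{proposition}\label{prop:criterion}
There is a polynomial $W$ with the following property. Two hyperbolic presentations $\langle S_0\mid R_0\rangle$ and $\langle S\mid R\rangle$ of size at most $n$ define isomorphic groups if and only if there is a derivation of width $W(n)$ from $(R_0,S_0)$ to $(\emptyset,S)$, and likewise with the two presentations exchanged.
\end{proposition}
\begin{proof}
If both derivations exist, then each group maps onto the other by Lemma~\ref{lem:sound}. By Lemma~\ref{lem:facts}(4) the groups are isomorphic.

Conversely, suppose that both presentations define $G$, and take the identification and the chain from Proposition~\ref{prop:chain}. From now on places refer to $X$ again. By Proposition~\ref{prop:transport}, the complex $Q(D)$ has a canonical banding whose leaf graph $L$ satisfies $\sigma(L)\der(\emptyset,S)$.

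The sides of each bigon of $Q(D)$ are paired along their whole length. So $L$ arises from $D$ by subdividing or collapsing edges and making identifications inside the graphs $D_H$. An edge of $K_0$ passes at most once through each separating edge of $D$, and through at most one edge of each $D_H$. Hence its image in $L$ is a reduced path. At each corner of $K_0$, extend the identification that defined $D$ by the band at that corner of the central triangle. This is a banding of $K_0$ with leaf graph $L$, whose non-trivial central sides are those of $Q(D)$. Proposition~\ref{prop:zip}(2) gives
\[(R_0,S_0)\der\sigma(L)\der(\emptyset,S).\]
The other derivation exists by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Proposition~\ref{prop:criterion} and Lemma~\ref{lem:sound}.

For the lower bound we reduce from the following problem. Given rules of the form $ab\leftrightarrow cd$ over a finite alphabet, and two words $u,w$ of the same length $m\geq2$, decide whether the rules transform $u$ into $w$. This problem is \PSPACE-hard (compare \cite{LP}). Indeed, such rules can describe the steps of a deterministic polynomial-space machine with a unique accepting configuration, at which it halts. By determinism, a configuration that is connected to the accepting one leads to it.

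Let $V$ be the vector space over $\mathbb F_2$ with basis the pairs $(i,a)$, where $1\leq i\leq m$ and $a$ is a letter. A word $u$ gives the vector $v_u=\sum_i(i,u_i)$. For each rule $ab\leftrightarrow cd$ and each $i<m$ add a stable letter. It conjugates $(i,a)$ to $(i,c)$ and $(i+1,b)$ to $(i+1,d)$, and it commutes with all basis vectors at positions other than $i$ and $i+1$. Let $\Gamma$ be the resulting multiple HNN extension of $V$. The vector $v_u$ lies in the domain of this partial isomorphism exactly when $u$ has $ab$ at position $i$. Since $V$ is abelian, Britton's lemma shows that $v_u$ and $v_w$ are conjugate in $\Gamma$ exactly when the rules transform $u$ into $w$. Put
\[\Gamma(u,w)=\langle\,\Gamma,y,z\mid y^2=v_u,\ z^3=v_w\,\rangle.\]
This is the fundamental group of a finite graph of finite groups with vertex groups $V$, $\Z/4$ and $\Z/6$, so it is virtually free. Present $V$ by squares and commutators. A word can be brought to reduced form from left to right, with at most one pinch and polynomially many applications of relators for each letter. So a polynomial $\kappa$ suffices, and we can write down a hyperbolic presentation in polynomial time.

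If $v_u$ and $v_w$ are conjugate in $\Gamma$, then conjugating $z$ gives $\Gamma(u,w)\cong\Gamma(u,u)$. Conversely, in $\Gamma(u,u)$ the square of an element of order $4$ is the cube of an element of order $6$. In $\Gamma(u,w)$ every element of order $4$ is conjugate to $y^{\pm1}$, and every element of order $6$ is conjugate to $z^{\pm1}$. So an isomorphism forces $v_u$ and $v_w$ to be conjugate in $\Gamma(u,w)$. The two new vertex groups are abelian and each is attached by a single edge, so $v_u$ and $v_w$ are then conjugate in $\Gamma$. This completes the reduction.
\end{proof}

\section{Conclusion}

Once an isoperimetric constant is supplied, isomorphism of hyperbolic groups is complete for polynomial space. In this input model the whole class is no harder than its subclass of virtually free groups.

Our lower bound uses splittings over finite subgroups of exponential order, and its presentations are not length-reducing. This leaves two questions. Is the problem still \PSPACE-hard for one-ended groups? Is it still \PSPACE-hard when the input must be a rewriting system for Dehn's algorithm? It would also be interesting to know whether derivations of polynomial width exist for groups that are hyperbolic relative to abelian subgroups, where Step 1 of Lemma~\ref{lem:period} would need a replacement.

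\begin{thebibliography}{99}
\bibitem{BH} M. R. Bridson and A. Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\bibitem{CCPP} J. Chalopin, V. Chepoi, P. Papasoglu and T. Pecatte. Cop and robber game and hyperbolicity. \emph{SIAM J. Discrete Math.} 28, 2014. arXiv:1308.3987.
\bibitem{CE} L. Ciobanu and M. Elder. The complexity of solution sets to equations in hyperbolic groups. \emph{Israel J. Math.} 245, 2021. arXiv:2001.09591.
\bibitem{CF} M. Clay and M. Forester. Whitehead moves for $G$-trees. \emph{Bull. Lond. Math. Soc.} 41, 2009. arXiv:0710.2107.
\bibitem{DGr} F. Dahmani and D. Groves. The isomorphism problem for toral relatively hyperbolic groups. \emph{Publ. Math. IH\'ES} 107, 2008.
\bibitem{DGEq} F. Dahmani and V. Guirardel. Foliations for solving equations in groups: free, virtually free, and hyperbolic groups. \emph{J. Topol.} 3, 2010. arXiv:0901.1830.
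\bibitem{DGIso} F. Dahmani and V. Guirardel. The isomorphism problem for all hyperbolic groups. \emph{Geom. Funct. Anal.} 21, 2011. arXiv:1002.2590.
\bibitem{Delzant} T. Delzant. L'image d'un groupe dans un groupe hyperbolique. \emph{Comment. Math. Helv.} 70, 1995.
\bibitem{DP} T. Delzant and L. Potyagailo. Accessibilit\'e hi\'erarchique des groupes de pr\'esentation finie. \emph{Topology} 40, 2001.
\bibitem{DEPQW} H. Dietrich, M. Elder, A. Piggott, Y. Qiao and A. Wei\ss. The isomorphism problem for plain groups is in $\Sigma_3^{\mathsf P}$. \emph{STACS}, 2022. arXiv:2110.00900.
\bibitem{Dunwoody} M. J. Dunwoody. The accessibility of finitely presented groups. \emph{Invent. Math.} 81, 1985.
\bibitem{GL} V. Guirardel and G. Levitt. Deformation spaces of trees. \emph{Groups Geom. Dyn.} 1, 2007. arXiv:math/0605545.
\bibitem{Kai} V. A. Kaimanovich. Boundary amenability of hyperbolic spaces. \emph{Contemp. Math.} 347, 2004.
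\bibitem{KP18} D. Kempa and N. Prezza. At the roots of dictionary compression: string attractors. \emph{STOC}, 2018.
\bibitem{KP96} A. Ko\'scielski and L. Pacholski. Complexity of Makanin's algorithm. \emph{J. ACM} 43, 1996.
\bibitem{Krstic} S. Krsti\'c. Actions of finite groups on graphs and related automorphisms of free groups. \emph{J. Algebra} 124, 1989.
\bibitem{LP} H. R. Lewis and C. H. Papadimitriou. Symmetric space-bounded computation. \emph{Theoret. Comput. Sci.} 19, 1982.
\bibitem{Mineyev} I. Mineyev. Straightening and bounded cohomology of hyperbolic groups. \emph{Geom. Funct. Anal.} 11, 2001.
\bibitem{Pl} W. Plandowski. Satisfiability of word equations with constants is in PSPACE. \emph{J. ACM} 51, 2004.
\bibitem{PR} W. Plandowski and W. Rytter. Application of Lempel--Ziv encodings to the solution of word equations. \emph{ICALP}, 1998.
\bibitem{RS} E. Rips and Z. Sela. Canonical representatives and equations in hyperbolic groups. \emph{Invent. Math.} 120, 1995.
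\bibitem{Sela} Z. Sela. The isomorphism problem for hyperbolic groups I. \emph{Ann. of Math.} 141, 1995.
\bibitem{SW} G. S\'enizergues and A. Wei\ss. The isomorphism problem for finite extensions of free groups is in PSPACE. \emph{ICALP}, 2018. arXiv:1802.07085.
\bibitem{Stallings} J. R. Stallings. Topology of finite graphs. \emph{Invent. Math.} 71, 1983.
\bibitem{WR} R. Weidmann and C. Reinfeldt. Makanin--Razborov diagrams for hyperbolic groups. \emph{Ann. Math. Blaise Pascal} 26, 2019.
\end{thebibliography}

\end{document}
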